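\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\An}{\mathbb A}
\newcommand{\G}{\mathcal G}
\newcommand{\fa}{\mathfrak a}
\newcommand{\sd}{\mathsf d}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Var}{Var}

\title{The exact order of distances in LQG structure graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\mathcal G_n$ be the graph spanned by $n$ consecutive vertices of the Liouville quantum gravity (LQG) structure graph, or mated-CRT map, with parameter $\gamma\in(0,2)$. Gwynne, Holden, and Sun proved that its expected diameter is $n^{\chi+o(1)}$ for some $\chi>0$. We determine this diameter up to constants for every $\gamma$. It has order $n^{1/d_\gamma}$ if $\gamma<\sqrt{8/3}$, order $n^{1/4}\log n$ if $\gamma=\sqrt{8/3}$, and order $n^{1-2/\gamma^2}$ if $\gamma>\sqrt{8/3}$, where $d_\gamma$ is the dimension of LQG. We also prove matching stretched exponential bounds for its upper tail.

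The rescaled graphs are tight in the Gromov--Hausdorff topology. For $\gamma<\sqrt{8/3}$ every subsequential limit has Minkowski dimension $d_\gamma$, whereas for $\gamma\ge\sqrt{8/3}$ the graphs converge to a line segment of explicit random length. The main tool is an up-to-constants comparison of graph distance with the LQG metric which fails with exponentially small probability.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Context: from exponents to orders of magnitude}

For $\gamma\in(0,2)$, a $\gamma$-Liouville quantum gravity (LQG) surface carries a random area measure and a random metric~\cite{DDDF,GM}, both built from a Gaussian free field (GFF). The metric has Hausdorff dimension $d_\gamma>2$. The function $\gamma\mapsto d_\gamma$ is increasing and $d_{\sqrt{8/3}}=4$~\cite{DG,GPkpz}.

Before this metric was constructed, Gwynne, Holden, and Sun~\cite{GHS} studied distances in a discretization of LQG called the structure graph. They showed that the subgraph spanned by $n$ consecutive vertices has expected diameter $n^{\chi+o(1)}$ for some $\chi=\chi(\gamma)$. They also pointed out that the $o(1)$ in the exponent prevents one from taking scaling limits~\cite[Remark 1.16]{GHS}. In this article we remove that error for all $\gamma$. There turns out to be exactly one value of $\gamma$ at which it hides a divergent factor.

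\subsection{The structure graph}

Let $Z=(L,R)$ be a two-sided planar Brownian motion whose coordinates have equal variances and correlation $-\cos(\pi\gamma^2/4)$. Times $s<t$ form an \emph{$L$-chord} if $L_s=L_t=\min_{[s,t]}L$. We define $R$-chords in the same way, and a \emph{chord} is a pair of either type.

The \emph{structure graph} (or \emph{mated-CRT map}) $\G$ has vertex set $\Z$. Vertices $x<y$ are adjacent if $y=x+1$ or if some chord has one end in $[x-1,x]$ and the other in $[y-1,y]$. Let $\G_n$ be the subgraph induced by $\{1,\dots,n\}$ and let
\[
\Delta_n:=\diam(\G_n),
\]
where paths are required to stay in $\G_n$. By Brownian scaling, $\G_n$ has the law of the graph denoted by $\G^{1/n}|_{(0,1]}$ in~\cite{GHS}.

\subsection{Basic notations}

We fix $\gamma\in(0,2)$ and set
\[
d:=d_\gamma,\qquad \xi:=\frac\gamma d,\qquad Q:=\frac2\gamma+\frac\gamma2>2,\qquad \nu:=1-\frac2{\gamma^2}.
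\]
By the monotonicity of $d_\gamma$, the number $d\nu-1$ has the sign of $\gamma-\sqrt{8/3}$.

The letters $c,C$ denote positive constants which may change from line to line and, unless we say otherwise, depend only on $\gamma$. We write $x\preceq y$ for $x\le Cy$, and $x\asymp y$ if $x\preceq y\preceq x$. We write $X_n=O_\PP(b_n)$ if $X_n/b_n$ is tight and $X_n=o_\PP(b_n)$ if $X_n/b_n\to0$ in probability. Euclidean balls are denoted by $B_r(z)$, the unit disk by $\mathbb D$, and closed graph-distance balls of $\G$ by $\mathcal B_r(x)$.

\subsection{Main results}

For $t\ge1$, define
\[
\fa(t):=\begin{cases}
t^{1/d_\gamma},&\gamma<\sqrt{8/3},\\
t^{1/4}\log(et),&\gamma=\sqrt{8/3},\\
t^{1-2/\gamma^2},&\gamma>\sqrt{8/3}.
\end{cases}
\]

\begin{thm}\label{thm-order}
For every $\gamma\in(0,2)$ we have $\E[\Delta_n]\asymp\fa(n)$ for $n\ge2$. Moreover, the laws of $\Delta_n/\fa(n)$ and of $\dist(1,n;\G_n)/\fa(n)$ for $n\ge2$ are tight in $(0,\infty)$.
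\end{thm}

This is the up-to-constants form of~\cite[Theorem 1.12]{GHS}. At the level of exponents it says that $\chi=\max\{1/d_\gamma,1-2/\gamma^2\}$, in agreement with~\cite[Conjecture 1.13]{GHS} with $\gamma_*=\sqrt{8/3}$. Our second result gives the upper tail.

\begin{thm}\label{thm-tail}
For every $\gamma\in(0,2)$ there are $c,C>0$ such that for integers $k$ and $n$,
\begin{align}
\PP[\Delta_n>Ck\,\fa(n/k)]&\le e^{-k}&&\text{if }1\le k\le n,\label{eq-tail-up}\\
\PP[\Delta_n>ck\,\fa(n/k)]&\ge e^{-Ck}&&\text{if }1\le k\le cn.\label{eq-tail-low}
\end{align}
\end{thm}

Thus for $\gamma\ne\sqrt{8/3}$ we have $-\log\PP[\Delta_n>tn^\chi]\asymp t^{1/(1-\chi)}$ whenever $C\le t\le cn^{1-\chi}$. For all $\gamma$ and $u\in(0,1-\chi)$,
\[
\PP[\Delta_n>n^{\chi+u}]=\exp\big(-n^{u/(1-\chi)+o(1)}\big).
\]
The bound for this probability in~\cite[Theorem 1.15]{GHS} is $O(e^{-cu^2(\log n)^2})$. The transition at $\sqrt{8/3}$ is also visible in the shape of the graph.

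\begin{thm}\label{thm-limit}
For every $\gamma\in(0,2)$, the metric spaces $\fa(n)^{-1}\G_n$ are tight in the Gromov--Hausdorff topology.
\begin{enumerate}
\item If $\gamma<\sqrt{8/3}$, every subsequential limit a.s.\ has Minkowski dimension $d_\gamma$.
\item If $\gamma\ge\sqrt{8/3}$, then $\E[\Delta_n]^{-1}\G_n$ converges in law to a line segment of length $(\ell^++\ell^-)/\E[\ell^++\ell^-]$. Here $\ell^+$ is the local time at time $1$ of the set of simultaneous running minima of $L|_{[0,\infty)}$ and $R|_{[0,\infty)}$, and $\ell^-$ is the same functional of $(Z_{1-t}-Z_1)_{t\ge0}$.
\end{enumerate}
\end{thm}

The same method sharpens the volume estimate of~\cite[Theorem 1.10]{GHS}.

\begin{thm}\label{thm-ball}
For every $\gamma\in(0,2)$, every integer $r\ge1$, and every $t\ge1$,
\[
\PP[\#\mathcal B_r(0)\ge tr^{d}]\le Ce^{-ct}\qquad\text{and}\qquad
\PP[\#\mathcal B_r(0)\le r^{d}/t]\le C\exp\big(-ct^{1/(d-1)}\big).
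\]
\end{thm}

We obtain no new information on the value of $d_\gamma$, and we do not prove that the limit in Theorem~\ref{thm-limit} is unique when $\gamma<\sqrt{8/3}$.

\subsection{Related works}

Ding and Gwynne~\cite{DG} proved that $\#\mathcal B_r(0)=r^{d_\gamma+o(1)}$; see~\cite{GPbounds,CC} for later bounds on $d_\gamma$. Their result concerns paths which may use all of $\G$, so it does not determine $\Delta_n$. Gwynne and Pfeffer~\cite{GPdla} proved that $\chi=1/d_\gamma$ for $\gamma=\sqrt2$. The preprint~\cite{OAI} gives metric scaling limits for spherical FK and spanning-tree maps, where there is no restriction on the paths.

The closest work to Theorems~\ref{thm-order} and~\ref{thm-tail} is that of B\"aumler and Hutchcroft~\cite{BH}. For a class of graphs which includes $\G_n$, they show that a maximal version of the distance is tight, with exponential tails, after division by an unidentified normalization of the form $n^{\chi+o(1)}$. We use their continuous-time metric, their maximal functional, and the renewal argument behind their tail bound (Lemma~\ref{lem-renewal}). Our task is to find the normalization and to show that the diameter itself has this order.

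In the continuum, Ang, Falconet, and Sun~\cite{AFS} proved that volumes of LQG metric balls have moments of all orders, and Gwynne and Sung~\cite{GS} proved the same for LQG diameters of space-filling SLE segments. From~\cite{AFS} we take the idea that a set of small LQG diameter forces the field to be low on the annuli which it crosses. An up-to-constants comparison between Liouville first passage percolation and the LQG metric is proved in~\cite{DGconst}.

\subsection{Outline}

Section~\ref{sec-prelim} lists the results we quote and proves some facts about chords. Section~\ref{sec-cover} compares graph distance in the whole of $\G$ with the LQG metric and proves Theorem~\ref{thm-ball}.

For $\gamma>\sqrt2$, the graph $\G_n$ is a string of beads separated by cut vertices. In Section~\ref{sec-pinch} we show that the distances across the beads are the jumps of a subordinator whose L\'evy measure has tail of order $r^{-d\nu}$. The three cases in the definition of $\fa$ correspond to $d\nu<1$, $d\nu=1$, and $d\nu>1$. Section~\ref{sec-sub} passes from typical vertices to all vertices by a recursion between scales. Section~\ref{sec-final} completes the proofs. Three lemmas about the GFF are proved in Appendix~\ref{sec-tech}.

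\section{Preliminaries}\label{sec-prelim}

\subsection{Background on LQG and SLE}

\subsubsection{The measure and the metric}

For a GFF-like field $f$, let $\mu_f$ be its LQG area measure and $D_f$ its LQG metric. We write $D_f(\cdot,\cdot;U)$ for the internal metric on an open set $U$. Both objects are locally determined by $f$. Adding a continuous function $\psi$ to $f$ multiplies the area element by $e^{\gamma\psi}$ and the length element by $e^{\xi\psi}$. Both are covariant under the conformal coordinate change $f\mapsto f\circ\varphi+Q\log|\varphi'|$~\cite{DS,GM,GMconf}.

Let $g$ be a whole-plane GFF, with circle averages $g_t(z)$, normalized by $g_1(0)=0$. Set
\begin{gather*}
\phi(z,t):=g_t(z)+Q\log t,\\
\Sigma(z,t):=\mu_g(B_{t/2}(z))^{1/\gamma}\vee\sup_{u,v\in B_{t/2}(z)}D_g(u,v;B_{3t/4}(z))^{1/\xi}.
\end{gather*}
The laws of the three variables in the next statement do not depend on $(z,t)$.
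\begin{itemize}
\item[(L)] The variable $e^{-\phi(z,t)}\Sigma(z,t)$ has finite moments of all orders in $(0,4/\gamma)$. The variables $e^{\phi(z,t)}\mu_g(B_t(z))^{-1/\gamma}$ and $e^{\phi(z,t)}D_g(\partial B_t(z),\partial B_{2t}(z))^{-1/\xi}$ have finite moments of all positive orders. See~\cite[Theorems 2.11 and 2.12]{RV} and~\cite[Propositions 3.1 and 3.9]{DFGPS}.
\end{itemize}

Let $h$ be a $\gamma$-quantum cone in the circle average embedding~\cite{DMS}, coupled with $g$ so that $h=g-\gamma\log|\cdot|$ on $\mathbb D$. We abbreviate $\mu=\mu_h$ and $D=D_h$. The measure $\mu$ is non-atomic and charges every open set, and $D$ is a length metric which induces the Euclidean topology. For $B\subset\C$ we put
\[
|B|_h:=\mu(B)^{1/\gamma}\vee(\diam_DB)^{1/\xi}.
\]
Bounding the logarithm on $B_{3t/4}(z)$ gives
\begin{equation}\label{eq-h-g}
|B_{t/2}(z)|_h\preceq(|z|+t)^{-\gamma}\,\Sigma(z,t)\qquad\text{if }|z|\ge t\text{ and }B_t(z)\subset\mathbb D.
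\end{equation}

\subsubsection{Space-filling SLE}

Let $\eta$ be an independent whole-plane space-filling SLE$_{16/\gamma^2}$ from $\infty$ to $\infty$, parametrized so that $\eta(0)=0$ and $\mu(\eta[s,t])=t-s$. Modulo parametrization, $\eta$ is a function of a field $\widehat g$ which is independent of $(g,h)$, and its law is invariant under translations and dilations~\cite{IG4}. The field $\widehat g$ is a whole-plane GFF viewed modulo integer multiples of a constant $\theta_*=\theta_*(\gamma)$, with uniformly distributed additive constant.
\begin{itemize}
\item[(S1)] If $U$ is a bounded open set, the restriction of $\widehat g$ to any neighborhood of $\overline U$ determines the collection of excursions of $\eta$ in $U$, modulo parametrization~\cite[Lemma 2.4]{GMS}.
\item[(S2)] Outside an event whose probability decays faster than every power of $\ep$, the following holds for all $\delta\le\ep$: each segment of $\eta$ in $\mathbb D$ of Euclidean diameter at least $\delta^{1/2}$ contains a ball of radius $\delta$~\cite[Proposition 3.4 and Remark 3.9]{GHM}.
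\end{itemize}

\subsubsection{Mating of trees}

We take $Z$ to be the boundary length process of $(h,\eta)$~\cite[Theorem 1.9]{DMS},~\cite{GHMS}. The \emph{cell} of the vertex $x$ is $\eta[x-1,x]$. More generally, for $\lambda>0$ the \emph{$\lambda$-cells} are the sets $\eta[(x-1)\lambda,x\lambda]$, $x\in\Z$. Let
\[
\mathcal P:=\{t\ge0: L_t=\min\nolimits_{[0,t]}L\text{ and }R_t=\min\nolimits_{[0,t]}R\}.
\]
\begin{itemize}
\item[(M1)] For $s\ne t$, we have $\eta(s)=\eta(t)$ if and only if $s$ and $t$ are linked by a finite chain of chords~\cite[Section 8.2]{DMS}.
\item[(M2)] The joint law of the increments of $Z$ and the function $(s,t)\mapsto D(\eta(s),\eta(t))$ is invariant under time shifts. It is also invariant under multiplying time by $\lambda$, $Z$ by $\lambda^{1/2}$, and $D$ by $\lambda^{1/d}$. See~\cite[Theorem 1.9 and Proposition 4.13]{DMS} and~\cite{GS}.
\item[(M3)] The surface parametrized by $\eta[0,\infty)$ is a quantum wedge of weight $2-\gamma^2/2$~\cite[Theorem 1.9]{DMS}.
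\end{itemize}

We spell out the standard description of this wedge; see~\cite{DMS,IG4} and~\cite[Section 2]{AHS}. If $\gamma\le\sqrt2$, then $\mathcal P=\{0\}$ and $\C\setminus\eta(-\infty,0]$ is connected. If $\gamma>\sqrt2$, then $\mathcal P$ is the closed range of a $\nu$-stable subordinator $(\tau_x)_{x\ge0}$, its inverse local time. In this case the components of $\C\setminus\eta(-\infty,0]$ are called \emph{beads}. They correspond bijectively to the components $(s,t)$ of $[0,\infty)\setminus\mathcal P$, and a bead is visited only during its interval $(s,t)$. It can be mapped conformally onto the strip $\R\times(0,\pi)$ so that $\eta|_{(s,t)}$ becomes a continuous curve in the closed strip from $-\infty$ to $+\infty$.

Indexed by local time, the beads form a Poisson process of quantum surfaces. Its intensity is a constant multiple of the image of $e^{-\gamma\nu y}\,dy\otimes\PP$ under the map which produces the field
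\begin{equation}\label{eq-bead}
y+X_{\operatorname{Re}(\cdot)}+\widetilde h
\end{equation}
on the strip. Here $(X_u)_{u\ge0}$ and $(X_{-u})_{u\ge0}$ are independent Brownian motions with variance $2$ and drift $-\gamma\nu$, conditioned to stay negative. The field $\widetilde h$ is the lateral part of an independent free-boundary GFF, and its law is invariant under horizontal translations.

\subsection{Basic properties of the structure graph}

It is convenient to use the following metric from~\cite{BH}, which does not refer to the integer grid.

\begin{defn}
Let $I$ be a closed interval. A \emph{route} in $I$ is a finite sequence of moves. Each move either slides along a subinterval of $I$, at a cost equal to its length, or jumps across a chord with both ends in $I$, at cost $1$. We let $\sd_I(s,t)$ be the infimum of the costs of routes in $I$ from $s$ to $t$.
\end{defn}

Suppose $(I,G)$ is $([0,n],\G_n)$ or $(\R,\G)$. If $x,y$ are vertices of $G$, $s\in[x-1,x]$, and $t\in[y-1,y]$, then
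\begin{equation}\label{eq-route}
\dist(x,y;G)\le2\sd_I(s,t)+1\qquad\text{and}\qquad\sd_I(s,t)\le2\dist(x,y;G)+1.
\end{equation}
Indeed, a route with $j$ jumps needs at most $j+1$ slides, and a slide of length $l$ can be replaced by at most $l+1$ edges. Conversely, a path with $j$ edges gives a route with at most $j$ jumps and $j+1$ slides of length at most $1$.

\begin{lem}\label{lem-interior}
Let $P\subset\C$ be a connected set which meets at most $N$ cells, and suppose that $\eta^{-1}(P)\subset I$. Then $\sd_I(s,t)\le2N$ for all $s,t\in\eta^{-1}(P)$.
\end{lem}
\begin{proof}
The cells cover $P$ by finitely many closed sets. So any two cells which meet $P$ are joined by a sequence of cells in which consecutive terms share a point of $P$. By (M1), the preimages of such a point are linked by chords with ends in $\eta^{-1}(P)$. Hence the corresponding intervals $[x-1,x]\cap I$ are connected to each other through common endpoints and chords in $I$. A route which uses each of them at most once costs at most $2N$.
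\end{proof}

\subsection{Chords and pinch times}

The next fact is known; see~\cite{Shi} and~\cite[Section 8.2]{DMS}. We include a short proof modeled on Burdzy's proof that Brownian motion has no points of increase~\cite{Bur}.

\begin{lem}\label{lem-mixed}
Almost surely there are no $u\in\R$ and $\delta>0$ such that $L_u=\min_{[u-\delta,u]}L$ and $R_u=\min_{[u,u+\delta]}R$. The same holds with $L$ and $R$ interchanged.
\end{lem}
\begin{proof}
By translation and scaling, it suffices to exclude $u\in[0,1]$ with $L_u=\min_{[0,u]}L$ and $R_u=\min_{[u,u+1]}R$. Fix a small $\ep>0$ and let $S_0=0$. Let $S_j'$ be the first time after $S_j$ at which $R=R_{S_j}-\ep$. Let $S_{j+1}$ be the first time $t\ge S_j'$ with $L_t=\min_{[0,t]}L$. The differences $S_{j+1}-S_j$ are i.i.d.

The variable $L_{S_0'}/\ep$ is a non-degenerate affine function of a Cauchy variable. Since $L$ must return to $(-\infty,0]$ between $S_0'$ and $S_1$,
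\[
\PP[S_1>1]\ge c\,\E[(L_{S_0'})_+\wedge1]\ge c\,\ep\log\ep^{-1}.
\]
So the expected number of $j$ with $S_j\le1$ is at most $C/(\ep\log\ep^{-1})$. A time $u$ as above lies in $[S_j,S_j']$ for one of these $j$, and then $R\ge R_{S_j}-\ep$ on $[S_j,S_j+1]$. Given the past at time $S_j$, this has probability at most $C\ep$. The total probability is at most $C/\log\ep^{-1}$, and we let $\ep\to0$.
\end{proof}

For real $n>0$, the \emph{forward pinch times} of $[0,n]$ are the elements of $\mathcal P\cap[0,n]$. The \emph{backward pinch times} are those $t\in[0,n]$ with $L_t=\min_{[t,n]}L$ and $R_t=\min_{[t,n]}R$. Forward pinch times come no later than the minimizer of $L|_{[0,n]}$, and backward ones no earlier. We will often use that a deterministic time is a.s.\ not the end of a chord.

\begin{lem}\label{lem-pinch}
For fixed $0<s<t<n$, the following hold a.s.
\begin{enumerate}
\item No chord $\{a,b\}$ satisfies $0\le a<p<b$ with $p\in\mathcal P$. Consequently every route in $[0,n]$ from $0$ to $n$ visits all pinch times of $[0,n]$, and every path from $1$ to $n$ in $\G_n$ visits all vertices $x$ for which $[x-1,x]$ contains a pinch time.
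\item If $\gamma\le\sqrt2$, any two distinct times with the same image under $\eta$ form a chord.
\item If $[s,t]$ contains no pinch time of $[0,n]$, then $\eta(s)$ and $\eta(t)$ lie in the same component of $\C\setminus(\eta(-\infty,0]\cup\eta[n,\infty))$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) For an $L$-chord we would have $L_p\le L_a=\min_{[a,b]}L$ and $R_p=\min_{[0,p]}R$, contrary to Lemma~\ref{lem-mixed}. The case of an $R$-chord is symmetric, and backward pinch times are handled by time reversal.

(2) Two chords of the same type with a common end can be merged, so in a shortest chain the types alternate. By Lemma~\ref{lem-mixed}, the two chords at an intermediate time of such a chain leave it in the same direction. That time is then a simultaneous running minimum, forward or backward, from a nearby rational time. There are no such times if $\gamma\le\sqrt2$.

(3) Let $F^-=\eta(-\infty,0]\cup\{\infty\}$ and $F^+=\eta[n,\infty)\cup\{\infty\}$. By (M1), (M3), and the stationarity and reversibility of $\eta$, neither set contains $\eta(s)$ or $\eta(t)$ or separates them. By Janiszewski's theorem, it suffices to show that $F^-\cap F^+$ is connected.

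Let $w\in\C\cap F^-\cap F^+$ and let $u_0,\dots,u_j$ be a shortest chain in $\eta^{-1}(w)$ from $(-\infty,0]$ to $[n,\infty)$. Suppose $j\ge2$. As in (2), the types alternate and the chain reverses direction at each step, so $u_0<u_2<u_1<n$. Assume that $u_{i+2}$ lies strictly between $u_i$ and $u_{i+1}$. If $u_{i+3}$ did not lie strictly between $u_{i+1}$ and $u_{i+2}$, then the chords $\{u_i,u_{i+1}\}$ and $\{u_{i+2},u_{i+3}\}$ would interlace. They have the same type, so $\{u_i,u_{i+3}\}$ would be a chord, contrary to minimality. By induction the chain never exceeds $u_1$, which is a contradiction. Hence $j=1$.

So $F^-\cap F^+$ consists of $\infty$ and the images of the chords which span $[0,n]$. For $y\le\min_{[0,n]}L$, let $b(y)$ be the first time after $n$ at which $L=y$. The images of the spanning $L$-chords are the points $\eta(b(y))$. The jumps of $b$ are chords, so these points form a continuous curve, which tends to $\infty$. The same holds for $R$.
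\end{proof}

\section{Quantitative comparison with the LQG metric}\label{sec-cover}

In this section paths are allowed to use the whole plane. We treat cells and sets of bounded LQG diameter on an equal footing.

\begin{defn}
A \emph{$\lambda$-piece} is either a segment $\eta[a,b]$ with $b-a\le\lambda$, or a path-connected set of $D$-diameter at most $\lambda^{1/d}$. A \emph{$(k,\lambda)$-cluster} is a connected union of at most $k$ $\lambda$-pieces which contains the origin.
\end{defn}

\begin{prop}\label{prop-cover}
There is a constant $A=A(\gamma)\ge1$ such that for each integer $k\ge1$ and each $\lambda>0$ there is an event $E(k,\lambda)$, of probability at least $1-Ae^{-k}$, on which every $(k,\lambda)$-cluster $K$ has the following two properties.
\begin{itemize}
\item[(a)] $K$ is covered by at most $Ak$ closed sets of $D$-diameter at most $A\lambda^{1/d}$. In particular, $\diam_DK\le A^2k\lambda^{1/d}$.
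\item[(b)] $K$ meets at most $Ak$ of the $\lambda$-cells.
\end{itemize}
\end{prop}

The idea is as follows. If (a) fails, then $K$ meets many disjoint Euclidean balls which are large for $h$. Each ball is surrounded by an annulus which $K$ crosses using few pieces, so $\phi$ is low on that annulus. For $\phi$ to recover over $j$ dyadic scales costs a factor of $2^{-Qj}$, while there are only about $4^j$ places where this can happen. Since $Q>2$, a union bound succeeds.

\subsection{Estimates in annuli}

Let $\An_j(z,t):=\{w:t/j<|w-z|<jt\}$. A random variable is \emph{local at $(z,t)$} if it is determined by the restrictions to $\An_4(z,t)$ of $\widehat g$ and of $g$ modulo additive constant. A finite family of pairs $(z,t)$ is \emph{$J$-sparse} if each of its annuli $\An_6(z,t)$ meets at most $J$ of the others. The next three lemmas are proved in Appendix~\ref{sec-tech}.

\begin{lem}\label{lem-decouple}
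For each $J$ there are $p\ge1$ and $C$, depending only on $J$ and $\gamma$, such that the following holds. If $(z_i,t_i)_{i=1}^m$ is $J$-sparse and $X_i\ge0$ is local at $(z_i,t_i)$, then $\E\prod_iX_i\le C^m\prod_i\|X_i\|_p$.
\end{lem}

\begin{lem}\label{lem-annulus}
For each $q\ge1$ there are $\beta>0$ and random variables $F(z,t),W(z,t)\ge1$, local at $(z,t)$ and with $L^q$ norms bounded uniformly in $(z,t)$, such that a.s.\ the following hold.
\begin{enumerate}
\item At most $4F(z,t)^2$ excursions of $\eta$ in $B_{2t}(z)$ reach $B_{t/2}(z)$.
\item Suppose $\An_4(z,t)\subset\mathbb D$. Let $K$ be a $(k,s^\gamma)$-cluster which meets both $B_{t/2}(z)$ and $\C\setminus B_{2t}(z)$, and let $k'$ be the number of its pieces contained in $\An_4(z,t)$. Then
\begin{equation}\label{eq-cross}
e^{\phi(z,t)}\le s\,(|z|+t)^\gamma(1+k')^\beta\,W(z,t).
\end{equation}
\end{enumerate}
\end{lem}

\begin{lem}\label{lem-origin}
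There is a $b_0>0$ such that $\PP\big[|B_{e^{-b_0k}}(0)|_h>e^{-k}\big]\preceq e^{-k}$ for $k\ge1$.
\end{lem}

\subsection{The skeleton of a tree of squares}

Let $S_*$ be the closed square of side $2^{-10}$ centered at $0$. A \emph{square} will mean a closed square obtained from $S_*$ by repeated dyadic subdivision. For a square $S$, let $z_S$ be its center, let $t_S$ be $16$ times its side length, and let $\widehat S:=B_{t_S/2}(z_S)$. If $S'\subset S$ then $\widehat{S'}\subset\widehat S$. A \emph{tree} is a finite non-empty set of squares which is closed under taking parents.

Given a tree $T$, go through its squares in non-decreasing order of size. Keep $S$ if all previously kept centers are at distance more than $32t_S$ from $z_S$. Label the kept squares $S_0,\dots,S_{m-1}$, with centers $z_i$ and radii $t_i=t_{S_i}$, so that each $z_i$ is as far as possible from $\{z_0,\dots,z_{i-1}\}$. Ties are broken by a fixed rule. We call $(z_i,t_i)_{i<m}$ the \emph{skeleton} of $T$. By construction,
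\begin{equation}\label{eq-sep}
|z_i-z_j|>32(t_i\vee t_j)\qquad\text{for }i\ne j.
\end{equation}

Let $\rho_0:=2^{-4}$ and $\rho_i:=\min_{j<i}|z_i-z_j|$ for $i\ge1$. This sequence is non-increasing. For $t\le\rho_0$, the points of $\mathcal N_t:=\{z_i:\rho_i\ge t\}$ are at mutual distance at least $t$, and every $z_j$ is within distance $t$ of $\mathcal N_t$.

A \emph{node} is a pair $(i,t)$ with $t\in2^{\Z}\cap[t_i,\rho_i]$. Let $n_i$ be the number of nodes with first coordinate $i$, and let $N:=\sum_in_i$. A node $(i,t)$ is \emph{free} if there is no $j$ with $|z_j-z_i|\in[t/8,8t]$. By~\eqref{eq-sep}, $(i,t_i)$ and $(i,4t_i)$ are free nodes. Let $u_i\ge4t_i$ be the largest $t$ for which $(i,t)$ is a free node. Note that $u_0=2^{-4}$.

\begin{lem}\label{lem-skeleton}
Skeletons have the following properties, with universal constants.
\begin{enumerate}
\item $\#T\le CN$.
\item At most $Cm$ nodes are not free. In particular, at least $cN$ nodes are free.
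\item The pairs $(z_i,t)$, as $(i,t)$ ranges over the free nodes, form a $C$-sparse family.
\item The balls $B_{t_i}(z_i)$ are disjoint from each other and from all of the annuli $\An_4(z_j,u_j)$. For a deterministic skeleton, the variables $g_{t_i}(z_i)-g_{u_i}(z_i)$ are independent.
\item For each $\ep>0$, there are at most $C_\ep^m(4+\ep)^N$ skeletons with given values of $m$ and $N$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) For $S\in T$ there is an $i$ with $t_i\le t_S$ and $|z_i-z_S|\le32t_S$. Choose $z_j\in\mathcal N_{t_S}$ within distance $t_S$ of $z_i$. Either $j=i$ or~\eqref{eq-sep} applies, so $t_j\le t_S$. Thus $(j,t_S)$ is a node and $|z_j-z_S|\le33t_S$. Each node arises in this way from boundedly many squares.

(2) Suppose $(i,t)$ is a node and $|z_j-z_i|\in[t/8,8t]$. Choose $z_l\in\mathcal N_{t/16}$ within distance $t/16$ of $z_j$. Then $l\ne i$, and $i':=i\vee l$ satisfies $t/16\le\rho_{i'}\le9t$ and $|z_{i'}-z_i|\le9t$. Given $i'$, there are boundedly many choices of $t$, and then of $z_i\in\mathcal N_t$. The number of free nodes is therefore at least $m\vee(N-Cm)\ge cN$.

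(3) If $\An_6(z_i,t)$ meets $\An_6(z_j,t')$ and $t'\le t/200$, then $|z_i-z_j|\in[t/8,8t]$, so $(i,t)$ is not free. Hence the annuli of two free nodes can meet only if their radii are within a factor of $200$. The claim follows since $\mathcal N_{t'}$ is $t'$-separated.

(4) Let $i\ne j$ and $x=|z_i-z_j|$. The distance from $z_j$ to a point of $B_{t_i}(z_i)$ lies in $(31x/32,33x/32)$, and $x\notin[u_j/8,8u_j]$. Together with~\eqref{eq-sep} and $u_i\ge4t_i$, this proves the first assertion. If $i<j$, then $x\ge\rho_j\ge u_j$, so $x>8u_j$. The distance from $z_i$ to a point of $\overline B_{u_j}(z_j)$ then lies in $(7x/8,9x/8)$, an interval which contains neither $t_i$ nor $u_i$. So $w\mapsto\operatorname{Cov}(g(w),g_{t_i}(z_i)-g_{u_i}(z_i))$ is harmonic near $\overline B_{u_j}(z_j)$. By the mean value property the increments are uncorrelated, and they are jointly Gaussian.

(5) For $i\ge1$, let $t$ be the largest power of $2$ not exceeding $\rho_i$ and choose $j<i$ with $|z_i-z_j|=\rho_i$. By~\eqref{eq-sep}, $(j,t)$ is a node, and we attach $i$ to it. List the indices in breadth-first order for these attachments, starting from $0$. We record the values $n_i$ in this order, and the number of indices attached to each node. There are at most $\binom{N+m}m^2$ possibilities, and these data determine every $t_i$. Given $z_j$, there are at most $C4^{n_i}$ possibilities for $z_i$, since it is the center of a square of side $2^{1-n_i}t/16$ within distance $2t$ of $z_j$. Likewise there are at most $C4^{n_0}$ possibilities for $z_0$. Finally, $\binom{N+m}m\le(1+\delta)^{N+m}\delta^{-m}$ for every $\delta>0$.
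\end{proof}

Let $p$ be the exponent of Lemma~\ref{lem-decouple} for the sparsity constant in (3). Let $a:=Q/2>1$ and let $a'$ be its conjugate exponent. From now on $F$, $W$, and $\beta$ are given by Lemma~\ref{lem-annulus} with $q=6a'p$.

\begin{lem}\label{lem-moment}
Fix a skeleton and a set $I\subset\{0,\dots,m-1\}$. Put $W_0:=e^{\phi(z_0,u_0)}$, put $W_i:=W(z_i,u_i)$ for $i\ge1$, and let
\[
X_I:=\prod_{i\in I}\Sigma(z_i,t_i)\,e^{-\phi(z_i,u_i)}\,W_i.
\]
Then $\E[X_I^2]\le C^m\,2^{-Q\sum_{i\in I}n_i}$.
\end{lem}
\begin{proof}
In $B_{t_i}(z_i)$, write $g$ as a zero-boundary GFF plus a harmonic function. Let $O_i$ be the supremum over $B_{3t_i/4}(z_i)$ of the absolute difference between this harmonic function and $g_{t_i}(z_i)$. The variable $O_i$ is local at $(z_i,t_i)$, and it has a fixed law with Gaussian tails. We have
\[
e^{-O_i}U_i\le e^{-\phi(z_i,t_i)}\Sigma(z_i,t_i)\le e^{O_i}U_i,
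\]
where $U_i$ is the analog of $\Sigma(0,1)$ for the zero-boundary field rescaled to $\mathbb D$. Since $4/\gamma>2$, (L) and H\"older's inequality give $\E U_i^2\le C$.

By the Markov property and Lemma~\ref{lem-skeleton}(4), the $U_i$ are independent of each other and of the collection of all $O_j$, $W_j$, $\phi(z_j,t_j)$, and $\phi(z_j,u_j)$. With $\Phi:=\sum_{i\in I}(\phi(z_i,t_i)-\phi(z_i,u_i))$, it follows that
\[
\E[X_I^2]\le C^m\,\|e^{2\Phi}\|_a\,\Big\|\prod_{i\in I}e^{2O_i}\Big\|_{3a'}\Big\|\prod_{i\in I\setminus\{0\}}W_i^2\Big\|_{3a'}\|1\vee W_0^2\|_{3a'}.
\]
The last three norms are at most $C^m$, by Lemma~\ref{lem-decouple} and since $u_0$ is a constant. The summands of $\Phi$ are independent Gaussians with mean $-Q\log(u_i/t_i)$ and variance $\log(u_i/t_i)$. Hence
\[
\|e^{2\Phi}\|_a=\prod_{i\in I}(t_i/u_i)^{2Q-2a}=\prod_{i\in I}(t_i/u_i)^Q.
\]
The nodes $(i,t)$ with $t>u_i$ are not free, so $\sum_{i\in I}\log_2(u_i/t_i)\ge\sum_{i\in I}n_i-Cm$.
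\end{proof}

\subsection{Proof of Proposition~\ref{prop-cover}}

By (M2), it suffices to treat one value of $\lambda$ for each $k$. We take $\lambda=s^\gamma$ with $s=e^{-k}$, so that $\lambda^{1/d}=s^\xi$.
\medskip

\noindent\textit{Step 1: localization.} Let $E_0$ be the event that $|B_{e^{-b_0k}}(0)|_h\le s$ and that every $(k,\lambda)$-cluster lies in $S_*$. If a cluster leaves $S_*$, then~\eqref{eq-cross} at $(z,t)=(0,2^{-13})$ gives $We^{-\phi}\ge e^k(1+k)^{-\beta}$. The left side has a finite second moment. Together with Lemma~\ref{lem-origin}, this gives $\PP[E_0^c]\preceq e^{-k}$.
\medskip

\noindent\textit{Step 2: squares which are large for $h$.} Let $\Lambda\ge1$ be a constant to be chosen. Until it is chosen, other constants do not depend on it. Assume that $E_0$ occurs and let $K$ be a cluster. Let $T(K)$ be the set of squares $S$ which meet $K$ and satisfy $|\widehat S|_h>\Lambda s$. This set is either empty or a tree. In the latter case, consider its skeleton and let $I:=\{i:|z_i|\ge t_i\}$.

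On $E_0$ we have $|z_i|+t_i\ge e^{-b_0k}$ for all $i$. The balls $B_{t_i}(z_i)$ are disjoint, so at most one index lies outside $I$, and such an index has $n_i\le Ck$. We also have
\begin{equation}\label{eq-log}
\sum_i\log\frac{|z_i|+u_i}{|z_i|+t_i}\le\sum_{\text{nodes }(i,t)}\Big(1\wedge\frac t{|z_i|}\Big)\le C(m+k).
\end{equation}
Indeed, the nodes with $t<|z_i|$ contribute at most $2$ for each $i$. The others have $t\ge e^{-b_0k}/2$, and there are boundedly many of them for each $t$.

For $i\in I$, \eqref{eq-h-g} gives $\Sigma(z_i,t_i)\ge c\Lambda s(|z_i|+t_i)^\gamma$. For $i\ge1$, the set $K$ meets $S_i\subset B_{u_i/2}(z_i)$. It also meets $S_0$, which lies outside $B_{2u_i}(z_i)$ by~\eqref{eq-sep} and since $|z_0-z_i|>8u_i$. So~\eqref{eq-cross} applies at $(z_i,u_i)$, with some $k'=k_i$. By sparsity, $\sum_ik_i\le Ck$.

The factor of $X_I$ with index $i\ge1$ is therefore at least
\[
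c\Lambda\Big(\frac{|z_i|+t_i}{|z_i|+u_i}\Big)^\gamma e^{-\beta k_i}.
\]
The factor with index $0$, if present, equals $\Sigma(z_0,t_0)\ge c\Lambda e^{-Ck}$. By~\eqref{eq-log},
\begin{equation}\label{eq-large}
X_I\ge c^m\Lambda^{m-1}e^{-Ck}.
\end{equation}
For a fixed skeleton with $\sum_{i\notin I}n_i\le Ck$, Lemma~\ref{lem-moment} bounds the probability of~\eqref{eq-large} by
\[
C^m\Lambda^{-2(m-1)}e^{Ck}2^{-QN}.
\]
Apply Lemma~\ref{lem-skeleton}(5) with $4+\ep<2^Q$, and fix $\Lambda$ so large that the sum over $m$ converges. The sum over $N\ge C_1k$ is then at most $e^{-k}$ for a large constant $C_1$. By Lemma~\ref{lem-skeleton}(1), there is an event $E_1\subset E_0$ with $\PP[E_1^c]\preceq e^{-k}$ on which $\#T(K)\le Ck$ for every cluster $K$.

The maximal squares which meet $K$ and are not in $T(K)$ cover $K$. There are at most $4\#T(K)+1$ of them, and each has $D$-diameter at most $(\Lambda s)^\xi$. This proves (a).
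\medskip

\noindent\textit{Step 3: squares which meet many cells.} Let $M$ be a large constant. Let $T'(K)$ be the set of squares which meet $K$ and meet more than $M$ of the $\lambda$-cells. It is closed under taking parents. Assume that $E_1$ occurs, and consider the skeleton of any tree contained in $T'(K)$.

To a node $(i,t)$ with $t\le2^{-9}$, associate the ancestor $S$ of $S_i$ with side length $t/2$. This map is injective because $\mathcal N_t$ is $t$-separated, and $B_{2t}(z_i)\subset\widehat S$. Only boundedly many nodes have $t>2^{-9}$. So for all but $Ck$ nodes we have $S\notin T(K)$, and hence $\mu(B_{2t}(z_i))\le\Lambda^\gamma\lambda$.

For such a node, each excursion of $\eta$ in $B_{2t}(z_i)$ lasts for time at most $\Lambda^\gamma\lambda$, so it overlaps at most $\Lambda^\gamma+2$ of the intervals $[(x-1)\lambda,x\lambda]$. Since $S_i\subset B_{t/2}(z_i)$ meets more than $M$ $\lambda$-cells, Lemma~\ref{lem-annulus} gives $F(z_i,t)\ge c\sqrt M$.

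Let $N'\ge cN$ be the number of free nodes. If $N\ge C_2k$ for a large constant $C_2$, then at least half of the free nodes satisfy this bound, so
\[
\prod_{(i,t)\text{ free}}F(z_i,t)\ge(cM^{1/4})^{N'}.
\]
For a fixed skeleton this has probability at most $(CM^{-1/4})^{N'}$, by Lemma~\ref{lem-decouple}. There are at most $C^N$ skeletons with $N$ nodes. If $M$ is large, the sum over all skeletons with $N\ge C_2k$ is at most $e^{-k}$.

Outside this event, every tree in $T'(K)$ has at most $Ck$ squares, so $\#T'(K)\le Ck$. Covering $K$ as in Step 2, we find that it meets at most $M(4\#T'(K)+1)$ $\lambda$-cells. This proves (b).\qed

\subsection{Distances and balls in the whole graph}

A path from $0$ of $D$-length at most $k$ is a $(k,1)$-cluster. So Proposition~\ref{prop-cover}(b) and Lemma~\ref{lem-interior} bound graph distances from above. For lower bounds we use the following.

\begin{lem}\label{lem-lower}
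There is a $c=c(\gamma)>0$ such that for fixed $\ep,M>0$, the following holds with probability tending to $1$ as $r\to\infty$. If $s,t\in[0,Mr^d]$ and $D(\eta(s),\eta(t))\ge\ep r$, then $\sd_\R(s,t)\ge c\ep r$.
\end{lem}
\begin{proof}
Let $k=\lfloor\ep r/(2A^2)\rfloor$. By (M2) and a union bound, with probability tending to $1$ the conclusion of Proposition~\ref{prop-cover} holds with $\lambda=1$ and with the origin replaced by $\eta(x)$, for every integer $x\in[0,Mr^d+1]$. The cells of a path from $x$ with at most $k$ vertices then form a set of $D$-diameter at most $\ep r/2$. Now use~\eqref{eq-route}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-ball}]
We may assume that $t$ is large.

For the lower tail, let $n=\lceil r^d/t\rceil$ and $k=\lfloor\delta t^{1/(d-1)}\rfloor$ for a small constant $\delta$. If $k>n$, then $t>r^{d-1}$ and the event is empty. Otherwise let $k'=\lceil A^2k(n/k)^{1/d}\rceil+1\ge k$. The set $\eta[0,n]$ is a $(k,n/k)$-cluster, so on $E(k,n/k)$ each of its points is joined to $0$ by a path of $D$-length at most $k'$. If $E(k',1)$ also occurs, then $\{0,\dots,n\}\subset\mathcal B_{Ck'}(0)$. For small $\delta$ we have $Ck'\le r$. The probability in question is therefore at most $2Ae^{-k}$.

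For the upper tail, let $\rho=100A^3r$ and $j=\lfloor tr^d/(2\rho^d)\rfloor\asymp t$. If $\#\mathcal B_r(0)\ge tr^d$, then $\mathcal B_r(0)$ meets at least $j$ of the intervals $((x-1)\rho^d,x\rho^d]$. Joining $0$ by geodesics to one vertex in each of $j$ such intervals gives a $(2jr,1)$-cluster $K$ which meets at least $j$ of the $\rho^d$-cells. On $E(2jr,1)$, it is covered by $2Ajr$ sets of $D$-diameter at most $A$.

Take a maximal $\rho/2$-separated subset of $(K,D)$. If it has more than one point, then by connectedness the $D$-ball of radius $\rho/8$ around each point meets at least $\rho/(8A)$ of the covering sets. No covering set meets two of these balls. So there are at most $1+16A^2jr/\rho\le k:=\lfloor j/(2A)\rfloor$ points. The $D$-balls of radius $\rho/2$ around them form a $(k,\rho^d)$-cluster containing $K$. Since $Ak<j$, the event $E(k,\rho^d)$ fails. The probability in question is at most $Ae^{-2jr}+Ae^{-k}$.
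\end{proof}

\section{Distances inside and across beads}\label{sec-pinch}

We now restrict routes to an interval. In this section and the next, $n\ge1$ is a real number.

\subsection{Fixed times with no pinch time between them}

\begin{lem}\label{lem-bulk}
Fix $0<s<t<1$ and let $H_n$ be the event that $[sn,tn]$ contains no pinch time of $[0,n]$. Then $\sd_{[0,n]}(sn,tn)\mathbf 1_{H_n}=O_\PP(n^{1/d})$.
\end{lem}
\begin{proof}
On $H_n$, Lemma~\ref{lem-pinch} gives a connected open set $U$ which contains $\eta(sn)$ and $\eta(tn)$ and satisfies $\eta^{-1}(U)\subset[0,n]$. The variable
\[
n^{-1/d}\big(D(0,\eta(sn))+D(\eta(sn),\eta(tn);U)\big)\mathbf 1_{H_n}
\]
is finite, and by (M2) its law does not depend on $n$. If $H_n$ occurs and this variable is less than $M$, then some path in $U$ from $\eta(sn)$ to $\eta(tn)$ is contained in a $(k,1)$-cluster with $k=\lceil Mn^{1/d}\rceil$. By Proposition~\ref{prop-cover} and Lemma~\ref{lem-interior}, we then have $\sd_{[0,n]}(sn,tn)\le2Ak$ outside an event of probability $Ae^{-M}$.
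\end{proof}

\subsection{The distance subordinator}

Assume in this subsection that $\gamma>\sqrt2$, and put $\alpha:=d\nu\in(0,d)$. Let
\[
Y_x:=\sd_{[0,\tau_x]}(0,\tau_x),\qquad x\ge0.
\]
By Lemma~\ref{lem-pinch}, $Y_y-Y_x=\sd_{[\tau_x,\tau_y]}(\tau_x,\tau_y)\le\tau_y-\tau_x$ for $x<y$. By the strong Markov property, $(\tau,Y)$ is a bivariate subordinator without drift. A bead with time interval $(s,t)$ produces a jump of $Y$ of size $\sd_{[s,t]}(s,t)$. Let $\Pi$ be the L\'evy measure of $Y$.

\begin{prop}\label{prop-levy}
We have $\Pi[r,\infty)\asymp r^{-\alpha}$ for $r\ge1$.
\end{prop}

Define the \emph{length} of a bead to be the infimum of the $D$-lengths of paths in the bead which correspond to paths from $-\infty$ to $+\infty$ in the open strip.

\begin{lem}\label{lem-beads}
Almost surely the beads traced before time $\tau_1$ have bounded lengths, and for at least one of them the time interval $(s,t)$ satisfies $\eta(s)\ne\eta(t)$.
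\end{lem}
\begin{proof}
Let $l_0$ be the length for the field~\eqref{eq-bead} with $y=0$. Let $\Xi_j$ be the $D_{\widetilde h}$-distance from $(j,3/2)$ to $(j+1,3/2)$ inside the rectangle $(j-1,j+2)\times(1,2)$. Then
\[
l_0\le\sum_{j\in\Z}\exp\Big(\xi\sup_{[j-1,j+2]}X\Big)\,\Xi_j.
\]
The $\Xi_j$ are identically distributed and independent of $X$. On the rectangle, $\widetilde h$ can be written as a whole-plane GFF plus a continuous function whose supremum norm has Gaussian tails. Since $d\xi=\gamma<4/\gamma$, (L) and H\"older's inequality give $\E\Xi_0^d<\infty$. Also $X\le0$, and $\PP[\sup_{[j-1,j+2]}X>-\gamma\nu|j|/2]\preceq e^{-c|j|}$. By Minkowski's inequality, $\E l_0^d<\infty$.

So all lengths are finite, and the intensity of beads of length at least $1$ is a constant times
\[
\int_\R e^{-\gamma\nu y}\,\PP[e^{\xi y}l_0\ge1]\,dy=\frac{\E l_0^{\alpha}}{\gamma\nu}<\infty.
\]
This proves the first assertion.

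For the second, recall that the left boundary of $\eta(-\infty,0]$ is a flow line from $0$, which can hit itself only after winding around $0$~\cite{IG4}. So $\eta(s)\ne\eta(t)$ unless the boundary of the bead surrounds $0$. Infinitely many beads are traced during $[\tau_{1/2},\tau_1]$. They stay at positive distance from $0$ and their Euclidean diameters tend to $0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-levy}]
Multiplying $D$ by $r$ corresponds under (M2) to multiplying time by $r^d$ and local time by $r^\alpha$. By Lemma~\ref{lem-beads}, there are therefore $M,\ep>0$ such that for each $r$ the following hold with probability at least $9/10$.
\begin{itemize}
\item We have $\tau_{r^\alpha}\le Mr^d$ and $\diam_D\eta[0,\tau_{r^\alpha}]<Mr$.
\item Every bead traced before time $\tau_{r^\alpha}$ has length less than $Mr$.
\item One of these beads has $D(\eta(s),\eta(t))\ge\ep r$.
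\end{itemize}
For large $r$, with probability at least $3/4$ the event $E(\lceil2Mr\rceil+2,1)$ and the event of Lemma~\ref{lem-lower} occur as well. Then $Y|_{[0,r^\alpha]}$ has a jump of size at least $c\ep r$.

On the other hand, consider any of the beads traced before $\tau_{r^\alpha}$, with time interval $(s,t)$. Take a path $P$ through it of $D$-length less than $Mr$ and join $P$ to the origin by a path of $D$-length less than $Mr$. By Proposition~\ref{prop-cover}, $P$ meets at most $Cr$ cells. The set $\eta^{-1}(P)$ lies in $(s,t)$ and accumulates at both $s$ and $t$. So $\sd_{[s,t]}(s,t)\le2Cr$ by Lemma~\ref{lem-interior}.

Thus the largest jump of $Y|_{[0,r^\alpha]}$ lies in $[c'r,C'r]$ with probability at least $3/4$. This means that $r^\alpha\Pi[c'r,\infty)\ge\log4$ and $r^\alpha\Pi(C'r,\infty)\le\log(4/3)$ for all large $r$. Bounded values of $r$ follow by monotonicity, since $\Pi[1,\infty)<\infty$.
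\end{proof}

\begin{lem}\label{lem-Y}
For each fixed $x>0$, the laws of $Y_{xn^\nu}/\fa(n)$ for $n\ge1$ are tight in $(0,\infty)$.
\end{lem}
\begin{proof}
Since $Y_x>0$ a.s., we need only consider large $n$. With probability $1-O(xM^{-\alpha})$, no jump before local time $xn^\nu$ exceeds $Mn^{1/d}$. The sum of the remaining jumps has mean at most
\[
Cxn^\nu\Big(1+\int_1^{Mn^{1/d}}r^{-\alpha}\,dr\Big)\le C_{M}\,x\,\fa(n).
\]
This gives the upper bound. For the lower bound, use the largest jump if $\alpha<1$ and the law of large numbers if $\alpha>1$. If $\alpha=1$, the sum of the jumps of size at most $n^{1/4}$ has mean of order $xn^{1/4}\log n$ and variance $O(xn^{1/2})$, so Chebyshev's inequality applies.
\end{proof}

\section{The upper bound via subadditivity}\label{sec-sub}

We return to general $\gamma\in(0,2)$. Following~\cite{BH}, let
\[
\Gamma(t):=\sup_{0\le u\le t}\sd_{[0,u]}(0,u),
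\]
and let $\Gamma^s$ be the same functional of $Z_{s+\cdot}-Z_s$. Then $\Gamma$ is non-decreasing, $\Gamma(t)\le t$, and $\Gamma(s+t)\le\Gamma(s)+\Gamma^s(t)$. In particular $\Gamma$ is continuous. By~\eqref{eq-route},
\begin{equation}\label{eq-Delta-Gamma}
\Delta_n\le4\Gamma(n)+1\qquad\text{for integers }n\ge1.
\end{equation}
Let $\sigma(t)$ be $1$ plus the smallest median of $\Gamma(t)$. The goal of this section is the following.

\begin{prop}\label{prop-sigma}
We have $\sigma(n)\preceq\fa(n)$ for $n\ge1$.
\end{prop}

\subsection{A renewal bound}

\begin{lem}\label{lem-renewal}
For $m>0$ and integers $j,k\ge1$,
\[
\PP[\Gamma(m)>j\sigma(m)]\le2^{-j}\qquad\text{and}\qquad\PP[\Gamma(km)>8k\sigma(m)]\le e^{-k}.
\]
\end{lem}
\begin{proof}
Let $T_0=0$ and $T_{i+1}=T_i+\inf\{t:\Gamma^{T_i}(t)\ge\sigma(m)\}$. By continuity and subadditivity, $\Gamma(t)\le i\sigma(m)$ for $t\le T_i$. By the strong Markov property the gaps $T_{i+1}-T_i$ are i.i.d.\ (up to the first infinite one, if any), and each exceeds $m$ with probability at least $1/2$. The first event requires that none of the first $j$ gaps exceeds $m$. The second requires that fewer than $k$ of the first $8k$ gaps do, and we apply Hoeffding's inequality.
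\end{proof}

\subsection{Proof of Proposition~\ref{prop-sigma}}

For an integer $J\ge1$, divide $[0,n]$ into $J$ blocks by the grid points $t_j=jn/J$, and let
\[
G_{n,J}:=\max_{0\le j<J}\Gamma^{t_j}(n/J).
\]
Any two times in the same block are at $\sd_{[0,n]}$-distance at most $2G_{n,J}$. By Lemma~\ref{lem-renewal},
\begin{equation}\label{eq-G}
\PP[G_{n,J}>i\,\sigma(n/J)]\le J2^{-i}\qquad\text{for integers }i\ge1.
\end{equation}

Let $\Theta_n$ be the supremum of $\sd_{[0,n]}(u,v)$ over all $0\le u<v\le n$ such that $(u,v)$ contains no pinch time of $[0,n]$. For each fixed $J$,
\begin{equation}\label{eq-Theta}
\Theta_n\le4G_{n,J}+O_\PP(n^{1/d}).
\end{equation}
Indeed, if $(u,v)$ contains no grid point then $u$ and $v$ lie in one block. Otherwise, move from $u$ and $v$ to the first and last grid points in $(u,v)$, and apply Lemma~\ref{lem-bulk} to the finitely many pairs of grid points.

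Let $p$ be the last forward pinch time of $[0,n]$ and $q\ge p$ the first backward one. If $\gamma\le\sqrt2$, then $p=0$. Otherwise $\sd_{[0,p]}(0,p)\le Y_{xn^\nu}$ on the event $\{\tau_{xn^\nu}>n\}$, whose probability does not depend on $n$ and tends to $1$ as $x\to\infty$. By Lemma~\ref{lem-Y}, $\sd_{[0,p]}(0,p)=O_\PP(\fa(n))$. By time reversal the same holds for $\sd_{[q,n]}(q,n)$. Since $\sd_{[0,n]}(p,q)\le\Theta_n$ and $n^{1/d}\le\fa(n)$,
\begin{equation}\label{eq-ends}
\sd_{[0,n]}(0,n)\le4G_{n,J}+O_\PP(\fa(n)).
\end{equation}

Now let $J$ be a power of $2$ and let $n\ge J$. Apply~\eqref{eq-ends} to each interval $[0,t_j]$, divided into $j$ blocks. Since $G_{t_j,j}\le G_{n,J}$, we obtain
\[
\Gamma(n)\le G_{n,J}+\max_{1\le j\le J}\sd_{[0,t_j]}(0,t_j)\le5G_{n,J}+O_\PP(\fa(n)).
\]
The last term is at most $C_J\fa(n)$ with probability at least $3/4$, where $C_J$ depends on $J$. Using~\eqref{eq-G} with $i=2+\log_2J$ and enlarging $C_J$, we get
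\[
\sigma(n)\le C_J\,\fa(n)+5(2+\log_2J)\,\sigma(n/J).
\]
In all three regimes, $\fa(n/J)\le J^{-1/d}\fa(n)$. Fix $J$ so large that $5(2+\log_2J)J^{-1/d}\le1/2$. Then
\[
\frac{\sigma(n)}{\fa(n)}\le C_J+\frac12\,\frac{\sigma(n/J)}{\fa(n/J)}\qquad\text{for }n\ge J.
\]
Since $\sigma\le J+1$ on $[1,J]$, the proposition follows by iteration.\qed

\section{General distance estimates and scaling limits}\label{sec-final}

From now on $n$ is an integer.

\subsection{Proofs of Theorems~\ref{thm-order} and~\ref{thm-tail}}

\begin{proof}[Proof of Theorem~\ref{thm-tail}]
The bound~\eqref{eq-tail-up} follows from~\eqref{eq-Delta-Gamma}, Proposition~\ref{prop-sigma}, and Lemma~\ref{lem-renewal} with $m=n/k$. For~\eqref{eq-tail-low} we may assume that $m=n/k$ is large. By~\eqref{eq-route}, it suffices to show that $\PP[\sd_{[0,n]}(0,n)\ge ck\fa(m)]\ge e^{-Ck}$.
\medskip

\noindent\textit{Case 1: $\gamma>\sqrt2$.} By scaling and Lemma~\ref{lem-Y}, there are $x,c>0$ such that
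\[
\PP[\tau_{xm^\nu}\le m,\ Y_{xm^\nu}\ge c\fa(m)]\ge1/2.
\]
With probability at least $2^{-k}$, this holds for $k$ consecutive increments of $(\tau,Y)$. In that case Lemma~\ref{lem-pinch} gives $\sd_{[0,n]}(0,n)\ge ck\fa(m)$.
\medskip

\noindent\textit{Case 2: $\gamma\le\sqrt2$.} Let $H$ be the event that
\[
|m^{-1/2}L_{tm}+t|\vee|m^{-1/2}R_{tm}+t|\le1/100\qquad\text{for all }t\in[0,1].
\]
Its probability is positive and does not depend on $m$. On $H$, no chord joins $[0,m/3]$ to $[2m/3,m]$. By Lemma~\ref{lem-pinch}(2), the images of these intervals under $\eta$ are disjoint, so they are at positive $D$-distance. By (M2) and Lemma~\ref{lem-lower}, there is a $c>0$ such that for large $m$ the event
\[
H':=H\cap\big\{\sd_{[0,m]}([0,m/3],[2m/3,m])\ge cm^{1/d}\big\}
\]
has probability at least $c$.

The event $H'$ depends only on $Z|_{[0,m]}$. So its translates to the $k$ intervals $[jm,(j+1)m]$ all occur with probability at least $c^k$. In that case $L$ and $R$ both decrease strictly over every subinterval of $[0,n]$ of length $m/20$, so all chords in $[0,n]$ are shorter than $m/20$. A route from $0$ to $n$ must then cross the middle third of each interval $[jm,(j+1)m]$ without leaving that interval. Its cost is at least $ckm^{1/d}$.
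\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-order}]
By~\eqref{eq-Delta-Gamma}, Lemma~\ref{lem-renewal}, and Proposition~\ref{prop-sigma}, the variables $\Delta_n/\fa(n)$ have uniformly exponential tails. It remains to show that $\fa(n)/\dist(1,n;\G_n)$ is tight, and only large $n$ matter.

If $\gamma\le\sqrt2$, this follows from Lemma~\ref{lem-lower} and~\eqref{eq-route}, since $n^{-1/d}D(0,\eta(n))$ is a positive variable with a fixed law. If $\gamma>\sqrt2$, then $\sd_{[0,n]}(0,n)\ge Y_{xn^\nu}$ on $\{\tau_{xn^\nu}\le n\}$. The probability of this event tends to $1$ as $x\to0$, uniformly in $n$, and we apply Lemma~\ref{lem-Y}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-limit}}

\noindent\textit{Step 1: tightness.} Let $M\ge1$ be an integer. Apply~\eqref{eq-G} with $i=M+2\log_2J$ for every power of two $J\le n$. By Proposition~\ref{prop-sigma}, the following holds with probability at least $1-2^{1-M}$. For every power of two $J$, the space $\fa(n)^{-1}\G_n$ is covered by $J$ closed balls of radius $C(M+\log J)J^{-1/d}$. (For $J>n$ this is trivial.) By Gromov's criterion, these conditions define a compact set in the Gromov--Hausdorff topology. This proves tightness, and shows that every subsequential limit a.s.\ has upper Minkowski dimension at most $d$.
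\medskip

\noindent\textit{Step 2: the dimension for $\gamma<\sqrt{8/3}$.} Fix $\delta,\ep\in(0,1)$ and let $r=\lceil\ep n^{1/d}\rceil$. By Theorem~\ref{thm-ball}, $\E\#\mathcal B_r(x)\preceq\ep^dn$ for large $n$. By Markov's inequality, with probability at least $1-C\ep^\delta$ at least half of the vertices $x$ of $\G_n$ satisfy $\#\mathcal B_r(x)\le\ep^{d-\delta}n$. A greedy choice among them gives at least $\ep^{\delta-d}/2$ points of $\fa(n)^{-1}\G_n$ at mutual distance at least $\ep$.

This is a closed condition, so the probability bound passes to subsequential limits. The Borel--Cantelli lemma along $\ep=2^{-j}$ shows that the lower Minkowski dimension is at least $d-\delta$. Now let $\delta\to0$.
\medskip

\noindent\textit{Step 3: collapse for $\gamma\ge\sqrt{8/3}$.} In this range $n^{1/d}=o(\fa(n))$. By~\eqref{eq-G} and Proposition~\ref{prop-sigma}, $\E G_{n,J}\preceq J^{-1/d}\log(2J)\,\fa(n)$ for $n\ge J$. Letting $n\to\infty$ and then $J\to\infty$ in~\eqref{eq-Theta} gives $\Theta_n=o_\PP(\fa(n))$.

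Every vertex of $\G_n$ is within distance $2\Theta_n+1$ of a vertex whose interval contains a pinch time. By Lemma~\ref{lem-pinch}, the latter vertices lie on any geodesic from $1$ to $n$. So $\G_n$ is within Gromov--Hausdorff distance $o_\PP(\fa(n))$ of a segment of length $\dist(1,n;\G_n)$. Moreover,
\begin{equation}\label{eq-split}
\dist(1,n;\G_n)=\mathcal D_n^++\mathcal D_n^-+o_\PP(\fa(n)).
\end{equation}
Here $\mathcal D_n^+$ is the distance in $\G_n$ from $1$ to the vertex of the last forward pinch time, and $\mathcal D_n^-$ is the distance from $n$ to the vertex of the first backward pinch time.
\medskip

\noindent\textit{Step 4: the length of the segment.} For $i\ge1$, let $\zeta_i$ be the distance from $\lfloor\tau_{i-1}\rfloor+1$ to $\lfloor\tau_i\rfloor+1$ in the subgraph of $\G$ induced by the positive integers. By Lemma~\ref{lem-pinch}, these distances add up, and $\zeta_i$ is a function of the pair
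\[
\Big(\tau_{i-1}\bmod1,\ \ (Z_{\tau_{i-1}+t}-Z_{\tau_{i-1}})_{0\le t\le\tau_i-\tau_{i-1}}\Big).
\]
These pairs form a Markov chain whose second coordinates are i.i.d. The density of $\tau_1\bmod1$ is bounded below, so the chain satisfies Doeblin's condition. It can thus be coupled to agree eventually with its stationary version, whose $L^2$ correlations decay exponentially.

Let $\zeta$ have the stationary law of $\zeta_i$. As in~\eqref{eq-route}, each of $\zeta_i$ and $Y_i-Y_{i-1}$ is at most twice the other plus one. Proposition~\ref{prop-levy} gives $\PP[Y_1\ge r]\asymp r^{-\alpha}$, so $\PP[\zeta\ge r]\asymp r^{-\alpha}$ for $r\ge1$. Let $\mathfrak m(x):=\E[\zeta\wedge x]$. We claim that $\mathfrak m$ is slowly varying and that
\begin{equation}\label{eq-lln}
\frac1{x\,\mathfrak m(x)}\sum_{i\le x}\zeta_i\to1\qquad\text{in probability as }x\to\infty.
\end{equation}
If $\alpha>1$, then $\mathfrak m(x)$ has a positive finite limit and~\eqref{eq-lln} is the ergodic theorem. If $\alpha=1$, then $\mathfrak m(x)\asymp\log x$ and $\mathfrak m(2x)-\mathfrak m(x)=O(1)$. For the stationary chain, $\sum_{i\le x}(\zeta_i\wedge x)$ has variance $O(x^2)$. The number of $i\le x$ with $\zeta_i>x$ is tight, and $\max_{i\le x}\zeta_i=O_\PP(x)$. Hence $\sum_{i\le x}\zeta_i=x\,\mathfrak m(x)+O_\PP(x)$, which proves the claim.

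Let $b_n:=n^\nu\mathfrak m(n^\nu)\asymp\fa(n)$. By~\eqref{eq-lln}, slow variation, and monotonicity, $b_n^{-1}\sum_{i\le xn^\nu}\zeta_i\to x$ in probability, uniformly for $x$ in bounded sets. Let $\ell_n^\pm$ be the total local times of the forward and backward pinch times of $[0,n]$. By scaling, $n^{-\nu}(\ell_n^+,\ell_n^-)$ has the law of $(\ell^+,\ell^-)$.

The variable $\mathcal D_n^+$ lies between $\sum_{i\le\ell_n^+-1}\zeta_i$ and $\sum_{i\le\ell_n^++1}\zeta_i$. So $\mathcal D_n^+/b_n-n^{-\nu}\ell_n^+\to0$ in probability. By time reversal the same holds for $\mathcal D_n^-$ and $\ell_n^-$. By~\eqref{eq-split}, $b_n^{-1}\G_n$ converges in law to a segment of length $\ell^++\ell^-$. Finally, $\Delta_n/b_n$ has uniformly exponential tails, so $\E[\Delta_n]/b_n\to\E[\ell^++\ell^-]\in(0,\infty)$.\qed

\appendix

\section{Proofs of three technical lemmas}\label{sec-tech}

\subsection{Proof of Lemma~\ref{lem-decouple}}

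We use the following inequality of Chen, Dafnis, and Paouris~\cite[Theorem 1]{CDP}. Let $H_1,\dots,H_m$ be linear spaces of jointly Gaussian centered variables such that
\begin{equation}\label{eq-cdp}
\Var\Big(\sum_iV_i\Big)\le p_0\sum_i\Var(V_i)\qquad\text{for all }V_i\in H_i.
\end{equation}
If $X_i\ge0$ is $\sigma(H_i)$-measurable, then $\E\prod_iX_i\le\prod_i\|X_i\|_{p_0}$. It is stated there in finite dimensions, and extends to separable spaces by martingale convergence.

A $J$-sparse family splits into $J+1$ families in each of which the annuli $\An_6(z_i,t_i)$ are disjoint. By H\"older's inequality we may assume that all of them are disjoint. Let $\chi_i$ be a translated and dilated copy of a fixed smooth function, equal to $1$ on $\An_4(z_i,t_i)$ and supported in $\An_6(z_i,t_i)$.

For a smooth function $f$ of finite Dirichlet energy, let $f_i:=\chi_i\cdot(f-\bar f_i)$, where $\bar f_i$ is the mean of $f$ on $\An_6(z_i,t_i)$. The Poincar\'e inequality gives $\sum_i\|f_i\|_\nabla^2\le p_0\|f\|_\nabla^2$ for a universal $p_0\ge1$. If $\psi_i$ are mean-zero test functions supported in $\An_4(z_i,t_i)$, then
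\[
\sum_i\int f\psi_i=\sum_i\int f_i\psi_i\le\sum_i\|f_i\|_\nabla\Var\big((g,\psi_i)\big)^{1/2}\le\|f\|_\nabla\Big(p_0\sum_i\Var\big((g,\psi_i)\big)\Big)^{1/2}.
\]
Taking the supremum over $\|f\|_\nabla\le1$ gives~\eqref{eq-cdp} for the variables $(g,\psi_i)$. By independence, \eqref{eq-cdp} also holds for the spaces spanned by such pairings with both $g$ and $\widehat g$. This proves the lemma when each $X_i$ is unchanged by adding a constant to $\widehat g$.

In general, let $\theta_1,\dots,\theta_m\in[0,\theta_*]$. The function $\sum_i\theta_i\chi_i$ has Dirichlet energy at most $Cm$. By the Cameron--Martin formula and the Cauchy--Schwarz inequality,
\[
\Big(\E\prod_iX_i(g,\widehat g)\Big)^2\le C^m\,\E\prod_iX_i(g,\widehat g+\theta_i)^2.
\]
Average over independent uniform choices of the $\theta_i$. The right side becomes $C^m\E\prod_i\widetilde X_i$, where $\widetilde X_i$ is the average of $X_i(g,\widehat g+\theta)^2$ over $\theta$. The special case applies to the $\widetilde X_i$. Since $\widehat g+\theta$ has the law of $\widehat g$, we have $\|\widetilde X_i\|_{p_0}\le\|X_i\|_{2p_0}^2$.\qed

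\subsection{Proof of Lemma~\ref{lem-annulus}}

Let $F(z,t)$ be the smallest $F\ge1$ with the following property: for all $\delta\in(0,1]$, each segment of $\eta$ in $\An_3(z,t)$ of Euclidean diameter at least $\delta t$ contains a ball of radius $\delta^2t/F$. This variable is local by (S1). Its law does not depend on $(z,t)$, and it has all moments by (S2).

Each excursion in assertion (1) contains a segment in $\An_3(z,t)$ of diameter at least $t$, and hence a ball of radius $t/F$. These balls are disjoint, since segments with disjoint time intervals overlap in a $\mu$-null set. Comparing areas proves (1).

For $j\ge6$, let $\mathcal W_j$ be the set of points of $z+2^{-j}t\Z^2$ within distance $2^{-j}t$ of $\An_3(z,t)$. For $b>0$, define
\[
V:=1+e^{\phi(z,t)}\sum_{j\ge6}2^{-bj}\sum_{w\in\mathcal W_j}\Big(\mu_g(B_{2^{-j}t}(w))^{-1/\gamma}+D_g\big(\partial B_{2^{-j}t}(w),\partial B_{2^{1-j}t}(w)\big)^{-1/\xi}\Big).
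\]
All of these balls lie in $\An_4(z,t)$, so $V$ is local at $(z,t)$. The variable $\phi(z,t)-\phi(w,2^{-j}t)$ is Gaussian with mean and variance $O(j)$, and $\#\mathcal W_j\preceq4^j$. By (L), we can choose $b=b(q,\gamma)$ so that $\|V\|_{2q}$ is bounded. We set $\beta=2b$ and $W=C_qVF^b$ for a large constant $C_q$.

Let $K$ be as in (2). Some piece of $K$ meets the closure of $\An_2(z,t)$ and has Euclidean diameter at least $t/(10(1+k'))$. Otherwise all pieces meeting this closed annulus would lie in $\An_4(z,t)$, and their diameters would sum to less than $t/10$, so $K$ could not cross it. This piece contains a path in $\An_3(z,t)$ of diameter at least $\delta t$, where $\delta=1/(20(1+k'))$.

If the piece is a segment of $\eta$, we take the path to be a subsegment. It then contains a ball $B_{2^{-j}t}(w)$ with $w\in\mathcal W_j$ and $2^{-j}\ge c\delta^2/F$, and this ball has $\mu$-mass at most $s^\gamma$. Otherwise the path crosses $B_{2^{1-j}t}(w)\setminus B_{2^{-j}t}(w)$ for some $w\in\mathcal W_j$ with $2^{-j}\ge c\delta$, and the $D$-distance across this annulus is at most $s^\xi$. On $\An_4(z,t)$ we have $h-g\ge-\gamma\log(|z|+4t)$. In both cases, therefore,
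\[
s\ge(|z|+4t)^{-\gamma}\,e^{\phi(z,t)}\,(c\delta^2/F)^b/V,
\]
which gives~\eqref{eq-cross}.\qed

\subsection{Proof of Lemma~\ref{lem-origin}}

For $j\ge1$, cover the annulus $\{2^{-j-1}\le|z|\le2^{-j}\}$ by a bounded number of balls $B_{t/2}(z)$ centered in it, with $t=2^{-j-2}$. By~\eqref{eq-h-g}, (L), and the Cauchy--Schwarz inequality, for small $\ep>0$ we have
\[
\E\big[|B_{t/2}(z)|_h^\ep\big]\preceq t^{\ep(Q-\gamma)-\ep^2}.
\]
Since $Q>\gamma$, the exponent is positive for small $\ep$. By Markov's inequality there is a $c>0$ such that, with probability at least $1-C2^{-ci}$, every ball $B$ of every level $j\ge i$ satisfies $|B|_h\le2^{-cj}$. Sum the masses and the $D$-diameters of these balls. As $\mu(\{0\})=0$ and $D$ is continuous at $0$, we get $|B_{2^{-i}}(0)|_h\le C2^{-ci}$. Now take $i$ to be a large multiple of $k$.\qed

\end{document}
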